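# Multiplicity one for the twisted Gan–Gross–Prasad models

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gan, Gross and Prasad conjectured that the Weil representation of $\mathrm U(V)$ occurs at most once as a quotient of any irreducible representation of $\mathrm{GL}(V)$, or more generally of $\mathrm U(V\otimes_FK)$. We prove this over all local fields of characteristic zero. We also show that, for a given representation, at most one space $V$ contributes. We deduce their full local conjecture for $\mathrm{GL}(V)/\mathrm U(V)$ over $\mathbb R$ and, using Le's theorem on tempered representations, over $p$-adic fields with $p$ odd.

## 1. Introduction

Let $F$ be a local field of characteristic zero, and let $E,K$ be quadratic field extensions of $F$, possibly equal. Thus $F$ is $p$-adic, or $F=\mathbb R$ and $E=K=\mathbb C$. Fix a nontrivial additive character $\psi$ of $F$ and a character $\mu$ of $E^\times$ whose restriction to $F^\times$ is the quadratic character of $E/F$.

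For an $n$-dimensional skew-Hermitian space $V$ over $E$, let $\omega_V=\omega_{V,\psi,\mu}$ be the smooth Weil representation of $\mathrm U(V)$. The isometry class of the $E\otimes_FK$-module $V_K=V\otimes_FK$ depends only on $n$. So all the groups $\mathrm U(V)$ embed in one group $G=\mathrm U(V_K)$, which is $\mathrm{GL}_n(E)$ when $K=E$. For an irreducible smooth representation $\Pi$ of $G$, put
$$m_V(\Pi)=\dim\operatorname{Hom}_{\mathrm U(V)}(\Pi,\omega_V).$$
For $F=\mathbb R$, we take $\Pi$ to be a Casselman–Wallach representation and all linear maps to be continuous.

**Conjecture** ([GGP, Conjecture 2.1 and the first part of Conjecture 8.3]).

1. $m_V(\Pi)\le1$ for every irreducible $\Pi$.
2. If $K=E$ and $\Pi$ is generic, then $\sum_Vm_V(\Pi)=1$, where $V$ runs over isometry classes.
3. The space $V$ that contributes in (2) satisfies $\mu(\det V)=e(\Pi)$, where
$$e(\Pi)=\epsilon(\tfrac12,\Pi\times{}^\sigma\Pi^\vee\times\mu^{-1},\psi_E)\,c_\Pi(-1)^n\,\mu(-1)^{n(n-1)/2}.$$

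Here $\sigma$ is the conjugation of $E/F$, $\psi_E=\psi\circ\operatorname{tr}_{E/F}$, and $c_\Pi$ is the central character.

**Previous results.** The untwisted analogue of (1), where $K=F\times F$, is Sun's theorem [Sun] for $p$-adic $F$. The analogue for $E=F\times F$, the Asai case, is due to Chen, Sun and Weng [CSW]. When $E$ and $K$ are fields, the following was known.

- Gan, Gross and Prasad [GGP] treated $n\le2$, unitary principal series, and the Steinberg representation for $K=E$.
- Chen and Gan [CG] treated certain tempered packets for $K\ne E$.
- Le [Le1, Le2] proved the twisted conjectures for all **tempered** representations over $p$-adic fields of **odd** residual characteristic. The introduction of [Le2] explains the restriction on $p$.

Le's proofs use local trace formulas, which see the tempered spectrum. To my knowledge, (1) was open for general representations, as were (2) and (3) for general non-tempered generic representations and over $\mathbb R$.

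**New results.**

**Theorem A.** *For all $F,E,K$ as above and every irreducible $\Pi$,*
$$\sum_V m_V(\Pi)\le1.$$

This proves (1) in a stronger form, with no condition on $\Pi$ or on the residual characteristic.

**Theorem B.** *Let $K=E$ and let $\Pi$ be irreducible and generic. Write $\Pi=\pi_1\times\dots\times\pi_k$ with each $\pi_i$ essentially square-integrable (a character if $F=\mathbb R$).*

*(a) If $m_{V_i}(\pi_i)\neq0$ for all $i$, then $m_V(\Pi)=1$ for $V\cong\bigoplus V_i$, and $m_V(\Pi)=0$ for all other $V$.*

*(b) Parts (2) and (3) of the Conjecture hold if $F=\mathbb R$ or if $F$ has odd residual characteristic.*

Only the $p$-adic case of (b) uses the preprint [Le1]. In residual characteristic 2, we reduce (2) and (3) to square-integrable representations but do not prove them. We do not treat the finer parts of [GGP, Conjecture 8.3] for $K\neq E$, or positive characteristic.

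**Method.** We follow the strategy of [Sun]: descend to the nilpotent cone, remove the non-distinguished orbits by an uncertainty principle, and treat the remaining orbits directly. The linearization and homogeneity arguments go back to [JR, AGRS, AG].

The new feature is that descent produces generalized functions on $\mathfrak u(V)$ with coefficients in the Weil representation of $V\otimes W$, where $W$ is a Hermitian plane. If $W$ is split, they are scalar generalized functions on $\mathfrak u(V)\times V$, which are understood. But $W$ can be anisotropic, and this case is handled by Proposition 3.1.

## 2. Preliminaries

### 2.1. Weil representations

An *algebra* means $A=A^+\otimes_FE$, where $A^+$ is a finite product of finite extensions of $F$. Its involution $x\mapsto\bar x$ comes from $E$. A *space over $A$* is a finitely generated faithful $A$-module $V$ with a nondegenerate skew-Hermitian form. Taking traces makes $V$ a space over $E$ and a symplectic space over $F$. We define $\omega_V$ by restriction from the unitary group of the underlying $E$-space.

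Let $\rho(v)$, $v\in V$, be the Heisenberg operators, so that
$$\omega_V(h)\rho(v)\omega_V(h)^{-1}=\rho(hv).\tag{2.1}$$
Over $E$, the normalization is as follows [Ku; HKS, §1]. For a split space there is a unique representation satisfying (2.1) such that the stabilizer of a maximal isotropic subspace $X$ acts on the line of $\rho(X)$-coinvariants by $\mu(\det_X)|\det_X|_E^{1/2}$. In general, $\omega_V\otimes1$ is the restriction of $\omega_{V\oplus V^-}$ to $\mathrm U(V)\times1$, where $V^-$ carries the opposite form. Conventions that rescale $\psi$ or invert $\mu$ do not affect the proofs.

We use five standard properties. For $F=\mathbb R$, tensor products of Weil representations are completed.

**(W1)** The restriction of $\omega_{V_1\oplus V_2}$ to $\mathrm U(V_1)\times\mathrm U(V_2)$ is $\omega_{V_1}\otimes\omega_{V_2}$. Also $\overline{\omega_{V,\psi,\mu}}=\omega_{V,\bar\psi,\bar\mu}$.

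**(W2)** If $A$ is a field, then $\omega_V$ is the Weil representation for the data $(A/A^+,\psi\circ\operatorname{tr},\mu\circ N_{A/E})$.

Both follow by comparing the normalizations on doubled spaces.

**(W3)** Let $\delta$ be coordinatewise conjugation in an orthogonal basis of $V$, chosen over each simple factor of $A$. Then $\delta^2=1$ and $\langle\delta u,\delta v\rangle=\langle v,u\rangle$. There is an isomorphism $\omega_V\otimes\omega_V\cong\mathcal S(V)$ under which $(\delta h\delta,h)$ acts through $v\mapsto hv$, and the swap of the two factors acts through $v\mapsto-\delta v$.

To see this, use the Schrödinger model given by the two eigenspaces of $\delta$. Complex conjugation $C$ satisfies $C\rho(v)C=\rho(\delta v)$. Since $\overline{\mu(\bar x)}=\mu(x)$, the normalization gives $C\omega_V(h)C=\omega_V(\delta h\delta)$. So the symmetric form $B(\phi_1,\phi_2)=\int\phi_1\phi_2$ is invariant under $\rho(\delta v)\otimes\rho(v)$ and under $(\delta h\delta,h)$. The required isomorphism is the Weyl transform $\phi_1\otimes\phi_2\mapsto B(\phi_1,\rho(\cdot)\phi_2)$.

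**(W4)** Each character of $\mathrm U(1)$ occurs in $\omega_V$ for exactly one of the two skew-Hermitian lines $V$ over $E$. Moreover, the Conjecture holds for $n=1$ and $K=E$. This is due to Moen and Rogawski; see [GGP, §3.1].

**(W5)** *The mixed model* [MVW, Ch. 2–3]. Let $V$ be a space over $E$, and let $W$ be an anisotropic Hermitian space of dimension $r\geq 1$. Let $\Omega$ be any Weil representation of $\mathrm U(V)$ attached to $V\otimes_EW$. This means a smooth representation by unitary operators on the Heisenberg module of $V\otimes W$ that satisfies (2.1).

Let $X\subset V$ be a nonzero totally isotropic subspace, and put $V_0=X^\perp/X$. Then $\Omega=\mathcal S(W^{\dim X},\Omega_0)$, where $\Omega_0$ is a Weil representation attached to $V_0\otimes W$, and the following hold.

- The operators $\rho(X\otimes W)$ multiply by the characters of $W^{\dim X}$.
- The group $Z_X=\{g\in\mathrm U(V):g|_{X^\perp}=1\}$ multiplies by the functions $w\mapsto\psi(\operatorname{tr}(b\operatorname{Gram}(w)))$, where $b$ runs over the Hermitian matrices.
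- If $g$ stabilizes $X$ and induces $g_0$ on $V_0$, then, for a fixed unitary character $\eta$,
$$(\Omega(g)\phi)(0)=\eta(\det g|_X)\,|\det g|_X|_E^{r/2}\,\Omega_0(g_0)\phi(0).\tag{2.2}$$

Since $W$ is anisotropic, every $Z_X$-invariant functional on $\Omega$ is supported at $w=0$.

### 2.2. Generalized functions

Let $M$ be the set of $F$-points of a smooth variety. Let $\mathcal D(M,\Omega)$ be the space of bilinear forms on (Schwartz densities on $M$) $\times\,\Omega$, continuous if $F=\mathbb R$. We write its elements as generalized functions $T(x)$ with values in the dual $\Omega'$.

If a group $\Gamma$ acts on $M$ and $\Omega$, and $\chi$ is a character of $\Gamma$, then $\mathcal D(M,\Omega)^{\Gamma,\chi}$ denotes the subspace where $T(gx)=\chi(g)\,g\cdot T(x)$.

Suppose that $L$, the group of $F$-points of an algebraic group, acts algebraically on $M$ and smoothly on $\Omega$. Call a morphism $j:N\to M$ *transversal* if $(g,y)\mapsto gj(y)$ is a submersion $L\times N\to M$. An $L$-invariant $T$ then has a unique *restriction* $j^*T\in\mathcal D(N,\Omega)$ satisfying
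$$T(gj(y))=g\cdot(j^*T)(y).\tag{2.3}$$
Indeed, the left side is defined because push-forward along a submersion is continuous on Schwartz densities [AG, Appendix B]. After applying $g^{-1}$, it is left invariant in $g$, hence independent of $g$. The restriction vanishes on an open set $U\subset N$ if and only if $T$ vanishes on $Lj(U)$.

**Lemma 2.1.** *Suppose that $L$ is normal in $\Gamma$ and $\chi|_L=1$. Let $\Gamma'\subset\Gamma$ act on $M'$, preserving a regular function $D$. Let $j:\{D\ne0\}\to M$ be transversal and $\Gamma'$-equivariant. If $\mathcal D(M',\Omega)^{\Gamma',\chi}=0$, then every $T\in\mathcal D(M,\Omega)^{\Gamma,\chi}$ vanishes near the image of $j$.*

*Proof.* By (2.3), $j^*T$ is $(\Gamma',\chi)$-equivariant. For $\alpha\in C_c^\infty(F^\times)$, multiplication by $\alpha\circ D$ maps Schwartz densities on $M'$ continuously to Schwartz densities on $\{D\neq0\}$. So $(\alpha\circ D)j^*T$ extends by zero to an element of $\mathcal D(M',\Omega)^{\Gamma',\chi}=0$. As $\alpha$ is arbitrary, $j^*T=0$. ∎

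We use the following known theorem. For $p$-adic $F$ it is [Sun, Theorem D″], which in this case rests on [AGRS]. For $F=\mathbb R$ it is the Lie algebra form of the main theorem of [SZ1], and is proved there.

**Theorem 2.2.** *Let $V$ be a space over an algebra $A$, and let $\delta$ be as in (W3). Every $\mathrm U(V)$-invariant tempered generalized function on $\mathfrak u(V)\times V$ is invariant under $(Y,v)\mapsto(-\delta Y\delta,-\delta v)$.*

## 3. The anisotropic vanishing theorem

Let $V,W,\Omega$ be as in (W5), with $\dim_EV=n$. Put $H=\mathrm U(V)$, $\mathfrak s=\mathfrak{su}(V)$ and $d=\dim\mathfrak s=n^2-1$. Let $\mathcal N\subset\mathfrak s$ be the nilpotent cone. Fourier transforms on $\mathfrak s$ are taken with respect to the nondegenerate form $q(Y)=\operatorname{tr}(Y^2)$, which vanishes on $\mathcal N$.

**Proposition 3.1.** *Let $n\ge2$. If $T\in\mathcal D(\mathfrak s,\Omega)$ is $H$-invariant and both $T$ and $\widehat T$ are supported in $\mathcal N$, then $T=0$.*

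We begin with a lemma. Suppose that $V$ is a sum of lines $V(j)$, for $j=n-1,n-3,\dots,1-n$, with $V(i)\perp V(j)$ unless $i+j=0$. Suppose that $e\in\mathfrak u(V)$ maps each $V(j)$ onto $V(j+2)$, where $V(n+1)=0$. By the Jacobson–Morozov theorem, every regular nilpotent element has this form.

For $t\in F^\times$, let $h_t\in H$ act on $V(j)$ by $t^j$. Let $U_e\subset H$ be the group generated by the elements
$$\exp(ce^m),\qquad m\ge1,\quad c\in E,\quad\bar c=(-1)^{m+1}c.\tag{3.1}$$
Say that a nonzero $\lambda\in\Omega'$ has *weight* $w\in\mathbb R$ if each $h_t$ multiplies it by a scalar of absolute value $|t|^w$.

**Lemma 3.2.** *If $\lambda$ is $U_e$-invariant and has weight $w$, then $w\le0$.*

*Proof.* We use induction on $n$. If $n\le1$, then $h_t=1$ and $w=0$.

For $n\ge2$, apply (W5) to $X=V(n-1)$. The group $Z_X$ consists of the elements (3.1) with $m=n-1$. Hence $\lambda$ is supported at $0\in W$. There is therefore a monomial $P$ on $W$, of some degree $k\geq0$, such that
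$$(P\lambda)(\phi)=\lambda_0(\phi(0))\quad\text{with }0\ne\lambda_0\in\Omega_0'.$$
In the $p$-adic case take $P=1$. In the real case $\lambda$ involves only finitely many derivatives at $0$, and we take $P$ dual to one of maximal order.

In the real case, multiplication by a linear function is a multiple of some $d\rho(x)$ with $x\in X\otimes W$. Such an $x$ is fixed by $U_e$, and $h_tx=t^{n-1}x$. So in both cases $P\lambda$ is $U_e$-invariant of weight $w+k(n-1)$.

The space $V_0=X^\perp/X$ and the induced operator $e_0$ satisfy the same hypotheses as $(V,e)$, and $U_e$ maps onto $U_{e_0}$. By (2.2), $\lambda_0$ is $U_{e_0}$-invariant of weight $w+(k+r)(n-1)$. By induction this number is at most $0$, and so $w\leq 0$. ∎

*Proof of Proposition 3.1.* Let $\mathcal T$ be the space of all $T$ as in the statement, and suppose $\mathcal T\neq0$.

**Step 1: homogeneity.** We find a nonzero $T\in\mathcal T$ and an integer $k\ge0$ with
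$$T(t^2Y)=c(t)T(Y),\qquad|c(t)|=|t|^{2k-d}\qquad(t\in F^\times).\tag{3.2}$$

If $F$ is $p$-adic, both $T$ and $\widehat T$ are fixed by multiplication by $\psi(bq)$ for all $b\in F$. So, in the Weil representation of $\widetilde{\mathrm{SL}}_2(F)$ attached to $(\mathfrak s,q)$, $T$ is fixed by two opposite unipotent subgroups. It is then fixed by a lift of each diagonal matrix. This gives (3.2) with $k=0$.

If $F=\mathbb R$, let $\Delta$ be the Laplacian of $q$ and $\mathcal E$ the Euler operator. The operators
$$P_+=q/2,\qquad P_-=-\Delta/2,\qquad P_0=\mathcal E+d/2$$
form an $\mathfrak{sl}_2$-triple preserving $\mathcal T$. Since $T$ and $\widehat T$ have finite order and are supported in $\{q=0\}$, both $P_+$ and $P_-$ are locally nilpotent on $\mathcal T$. Choose $T\ne0$ with $P_+T=0$ and $P_-^NT=0$. Then
$$0=P_+^NP_-^NT=N!\prod_{j=0}^{N-1}(P_0-j)\,T.$$
So $P_0$ has an eigenvector in $\mathcal T$ with an integer eigenvalue $k\ge0$. It satisfies (3.2) with $c(t)=|t|^{2k-d}$.

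**Step 2: regular orbits.** Suppose that a regular nilpotent $e$ lies in $\operatorname{supp}T$. We construct a $U_e$-invariant functional of weight at least $n-1>0$, contradicting Lemma 3.2.

*The $p$-adic case.* The orbit $O$ of $e$ is open in $\mathcal N$. The stabilizer $H_e$ is abelian, hence unimodular. By Frobenius reciprocity,
$$T|_O=\Lambda(Y)\,d\nu(Y),\qquad\Lambda(geg^{-1})=g\lambda,$$
where $\nu$ is the invariant measure and $\lambda\ne0$ is $H_e$-invariant. Dilation by $t^2$ multiplies $\nu$ by $|t|^{\dim O}=|t|^{n^2-n}$, and multiplies Haar measure on $\mathfrak s$ by $|t|^{2d}$. Since $\Lambda(t^2e)=h_t\lambda$, (3.2) shows that $\lambda$ has weight $d-(n^2-n)=n-1$.

*The real case.* Complete $e$ to an $\mathfrak{sl}_2$-triple $(e,h,f)$ with $h_t=t^h$. The Kostant slice $S=e+\mathfrak s^f$ is transversal and meets $\mathcal N$ only in $e$. It has coordinates $y_1,\dots,y_{n-1}$, centred at $e$, such that $r_t=t^{-2}\operatorname{Ad}(h_t)$ multiplies $y_i$ by $t^{-2i-2}$. The restriction of $T$ to $S$ is a nonzero finite sum
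$$T_S=\sum_\alpha\lambda_\alpha\,\partial^\alpha\delta_0(y),\qquad\lambda_\alpha\in\Omega',$$
where $\delta_0$ is the Dirac function. By (2.3) and (3.2), $T_S(r_ty)=|t|^{d-2k}h_t\cdot T_S(y)$. So each nonzero $\lambda_\alpha$ has weight
$$2k-d+\sum_{i=1}^{n-1}(2i+2)(\alpha_i+1)\ \ge\ -(n^2-1)+(n^2+n-2)=n-1.$$

For $c,m$ as in (3.1), put $Z(Y)=cY^m\in\mathfrak u(V)$. Invariance of $T$ gives $\partial_{[Z,Y]}T=Z\cdot T$ for every constant $Z\in\mathfrak u(V)$. Apply this to a basis, multiply by the coordinates of $Z(Y)$, and sum. Since $[Z(Y),Y]=0$, we get $Z(Y)\cdot T(Y)=0$.

The map $Y\mapsto Z(Y)$ is $H$-equivariant, so (2.3) gives $Z(Y)\cdot T_S(Y)=0$. Choose $\lambda_\alpha\ne0$ with $|\alpha|$ maximal. The coefficient of $\partial^\alpha\delta_0$ in this equation is $Z(e)\lambda_\alpha$, which therefore vanishes. Thus $\lambda_\alpha$ is $U_e$-invariant, as required.

**Step 3: the other orbits.** There are finitely many nilpotent orbits. Let $O$ be one of maximal dimension in $\operatorname{supp}T$. It is open in $\operatorname{supp}T$, and it is not regular by Step 2.

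Its conormal space at $o\in O$ is the centralizer $\mathfrak s^o$. Over $\bar F$, the matrix $o$ is block diagonal with blocks of sizes $n_1,n_2>0$. It commutes with the traceless matrix $\operatorname{diag}(n_2I_{n_1},-n_1I_{n_2})$, on which $q=n_1n_2n\ne0$. Hence $q$ is not identically zero on $\mathfrak s^o$.

For $p$-adic $F$, Sun's uncertainty theorem [Sun, Theorem C.1] says the following. Suppose that a distribution is supported near $o$ in a submanifold, that its Fourier transform is supported in $\{q=0\}$, and that $q$ is not identically zero on the conormal space at $o$. Then the distribution vanishes near $o$.

The same conclusion holds here for $F=\mathbb R$. Indeed $\Delta^NT=0$ for some $N$. The operator $\Delta^N$ multiplies the top transversal symbol along $O$ by the $N$-th power of the restriction of $q$ to the conormal bundle. This multiplication is injective, so the symbol vanishes.

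Apply this to each scalar component $T(\cdot)(\phi)$ at every point of $O$. It shows that $T$ is supported in the closed set $\operatorname{supp}T\setminus O$, a contradiction. ∎

## 4. The linear theorem

A *pair* over an algebra $A$ consists of two spaces $V_1,V_2$ over $A$ that are either equal or non-isometric. Put
$$H_i=\mathrm U(V_i),\qquad L=H_1\times H_2,\qquad\Omega=\omega_{V_1}\otimes\omega_{V_2}.$$
We attach to the pair a group $\Gamma$ and a character $\chi$.

- If $V_1\not\cong V_2$, let $\Gamma=L$ and $\chi=1$.
- If $V_1=V_2$, let $\Gamma=L\rtimes\{1,s\}$, where $s$ swaps the factors of $L$ and of $\Omega$. Let $\chi|_L=1$ and $\chi(s)=-1$.

In the first case, $\mathcal D(M,\Omega)^{\Gamma,\chi}=0$ says that all $L$-invariant elements vanish. In the second, it says that they are all fixed by $s$.

For $a\in(A^+)^\times$, let $I_a$ be the set of conjugate-linear bijections $\iota:V_2\to V_1$ with
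$$\langle\iota u,\iota v\rangle=a\langle v,u\rangle.$$
It is empty or an $H_1$-torsor. Let $\Gamma$ act on $M_a=I_a\times\mathfrak u(V_2)$ by
$$(h_1,h_2)(\iota,Y)=(h_1\iota h_2^{-1},\,h_2Yh_2^{-1}),\qquad s(\iota,Y)=(a\iota^{-1},\,-\iota Y\iota^{-1}).$$

**Theorem 4.1.** *For every pair over $A$ and every $a$, we have $\mathcal D(M_a,\Omega)^{\Gamma,\chi}=0$.*

The next lemma supplies the smaller pairs needed for descent.

**Lemma 4.2.** *Let $(V_1,V_2)$ be a pair over $E$. Let $A\subset\operatorname{End}_E(V_2)$ be a commutative semisimple $E$-subalgebra stable under adjoints, and let $a\in A^\times$ be self-adjoint. Let $\iota:V_2\to V_1$ be an $E$-conjugate-linear bijection with $\langle\iota u,\iota v\rangle=\langle av,u\rangle$.*

*After replacing $\iota$ by $h\iota$ for some $h\in H_1$, there is a pair $(V_1',V_2')$ over $A$ with underlying $E$-spaces $V_1,V_2$, with the given action of $A$ on $V_2$, and with $\iota\in I_a(V_1',V_2')$. Its group $\Gamma'$ is a subgroup of $\Gamma$, compatibly with $\chi$ and $\Omega$.*

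*Proof.* The adjoint makes $A$ an algebra in our sense. Let $b\in A$ act on $V_1$ by $\iota\bar b\iota^{-1}$. On both spaces we then have $\langle bu,v\rangle=\langle u,\bar bv\rangle$. So each form is $\operatorname{tr}_{A/E}$ of a unique $A$-valued skew-Hermitian form. This defines $V_1'$ and $V_2'$. The identity $\langle b\,\iota u,\iota v\rangle=\langle bav,u\rangle$ for all $b\in A$ shows that $\iota\in I_a(V_1',V_2')$.

If $V_1'\not\cong V_2'$, we are done. Otherwise let $h:V_1'\to V_2'$ be an isometry. Then $V_1\cong V_2$, so $V_1=V_2$ and $h\in H_1$. Replacing $\iota$ by $h\iota$ makes $V_1'=V_2'$. ∎

*Proof of Theorem 4.1.* We may assume $I_a\neq\emptyset$. We use induction, for all $(F,E,\psi,\mu)$ at once, on the largest rank $n$ of $V_2$ over a simple factor of the involutive algebra $A$.

**Reduction to $A^+$ a field.** By (W1), the objects $M_a$, $L$ and $\Omega$ are products over the factors of $A^+$. Suppose the theorem holds for each factor. Let $T$ be $L$-invariant, and fix test data in all factors but one. If $V_1\not\cong V_2$, some factor is a non-isometric pair, so $T=0$. If $V_1=V_2$, then $T$ is fixed by the swap in each factor, hence by their product $s$. So we may assume that $A^+$ is a field.

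**The case $a=b\bar b$.** The map $\iota\mapsto b^{-1}\iota$ identifies $M_a$ with $M_1$ equivariantly, so assume $a=1$. Let $\delta$ be as in (W3) for $V_2$. For $\iota\in I_1$, the map $\iota\delta$ is an isometry. Hence $V_1=V_2=V$.

Restrict to the transversal $\{\delta\}\times\mathfrak u(V)$, which meets every $L$-orbit. It is stable under the elements $(\delta h\delta,h)$ and under $s$, and $s$ acts on it by $Y\mapsto-\delta Y\delta$. By (W3), the required vanishing is exactly Theorem 2.2.

**The case where $a$ is not a norm.** Now $A$ is a field. By (W2) we may assume $A=E$ and $A^+=F$. Let $T\in\mathcal D(M_a,\Omega)^{\Gamma,\chi}$.

If $n=1$, then $V_1\not\cong V_2$. The stabilizer of $\iota$ in $L$ is $\{(z^{-1},z):z\bar z=1\}$, and it acts trivially on $\mathfrak u(V_2)$. By (W4) it fixes no nonzero functional on $\Omega$. So $T=0$.

Let $n\ge2$, and write $\mathfrak u(V_2)=\mathfrak z\oplus\mathfrak s$, where $\mathfrak z$ is the centre. Suppose that $(\iota,Y)\in M_a$ and that the semisimple part $Y_s$ is not in $\mathfrak z$. Apply Lemma 4.2 to $E[Y_s]$. After translation by $H_1$, the point lies in the subspace $M_a'\subset M_a$ attached to a pair $(V_1',V_2')$ all of whose ranks are less than $n$. The function
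$$D(\iota',Y')=\det\bigl(\operatorname{ad}Y'\mid\mathfrak u(V_2)/\mathfrak u(V_2')\bigr)^2$$
on $M_a'$ is $\Gamma'$-invariant. It is nonzero at $(\iota,Y)$, because $\mathfrak u(V_2')$ is the centralizer of $Y_s$. The inclusion into $M_a$ is transversal where $D\ne0$, because $H_1$ is transitive on $I_a$. Induction and Lemma 2.1 now give
$$\operatorname{supp}T\subset I_a\times(\mathfrak z+\mathcal N).\tag{4.1}$$

The group $\Gamma$ acts on the vector bundle $M_a\to I_a\times\mathfrak z$ by fibrewise isometries of $q$. So the partial Fourier transform along $\mathfrak s$ preserves $\mathcal D(M_a,\Omega)^{\Gamma,\chi}$. Hence (4.1) also holds for the transform of $T$.

Restrict $T$ to $\{\iota\}\times\mathfrak u(V_2)$ and integrate against a test density on $\mathfrak z$. Both operations commute with the partial Fourier transform. We obtain an $H_2$-invariant $T_0\in\mathcal D(\mathfrak s,\Omega)$ such that $T_0$ and $\widehat{T_0}$ are supported in $\mathcal N$. Here $h\in H_2$ acts on $\Omega$ by
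$$\omega_{V_1}(\iota h\iota^{-1})\otimes\omega_{V_2}(h).$$
Since $\operatorname{tr}_{E/F}\langle\iota u,\iota v\rangle=-a\operatorname{tr}_{E/F}\langle u,v\rangle$, this is a Weil representation attached to $V_2\otimes W$, where $W=\langle-a,1\rangle$. This plane is anisotropic because $a$ is not a norm. Proposition 3.1 gives $T_0=0$, and hence $T=0$. ∎

## 5. From the Lie algebra to the group

Let $(V_1,V_2)$ be a pair over $E$. On $E\otimes_FK$, the bar acts on the first factor, and $\theta$ denotes the conjugation of the second factor. We keep the two factors distinct even when $K=E$. The involution $\theta$ also acts on the modules $V_{i,K}$ and, by conjugation, on maps between them.

Let $\mathcal X$ be the set of $K$-linear, $E$-conjugate-linear bijections $\gamma:V_{2,K}\to V_{1,K}$ with $\langle\gamma u,\gamma v\rangle=\langle v,u\rangle$. Let $\Gamma$ act on $\mathcal X$ by
$$(h_1,h_2)\gamma=h_1\gamma h_2^{-1},\qquad s\gamma=\gamma^{-1}.$$

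**Theorem 5.1.** $\mathcal D(\mathcal X,\Omega)^{\Gamma,\chi}=0$.

*Proof.* Write $K=F(\xi)$ with $\theta(\xi)=-\xi$, and put
$$\kappa(Y)=(1+\xi Y)(1-\xi Y)^{-1}.$$
Fix $\gamma\in\mathcal X$. We show that every element of the space vanishes near $\gamma$.

**A normal form.** The element $x=\theta(\gamma)^{-1}\gamma$ lies in $\mathrm U(V_{2,K})$ and satisfies $\theta(x)=x^{-1}$. The same holds for its Jordan components $x_s$ and $x_u$.

The algebra $(E\otimes K)[x_s]$ is semisimple and stable under $\theta$ and under adjoints. By Galois descent it equals $A\otimes_FK$, for an algebra $A\subset\operatorname{End}_E(V_2)$ as in Lemma 4.2. By Hilbert's Theorem 90, $x_s=c/\theta(c)$ for some $c\in(A\otimes K)^\times$. Since $x_s\bar x_s=1$, the element $a=(c\bar c)^{-1}$ is fixed by $\theta$. So it lies in $A^+$.

Applying the inverse Cayley transform to the unipotent square root of $x_u$, we get $x_u=\kappa(Y_0)^2$. Here $Y_0\in\mathfrak u(V_2)$ is nilpotent and commutes with $A$.

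Put $\iota_0=\gamma\,\kappa(Y_0)^{-1}c^{-1}$. From $\theta(\gamma)=\gamma x^{-1}$ we get $\theta(\iota_0)=\iota_0$. So $\iota_0$ is a map $V_2\to V_1$, and it satisfies $\langle\iota_0u,\iota_0v\rangle=\langle av,u\rangle$.

After translating $\gamma$ by $H_1$, Lemma 4.2 gives a pair $(V_1',V_2')$ over $A$ whose space $M_a'$ contains $(\iota_0,Y_0)$. On the part of $M'_a$ where $\kappa(Y)$ is defined and invertible, set
$$j(\iota,Y)=\iota\,c\,\kappa(Y).$$
Since $ac\bar c=1$, this lies in $\mathcal X$. Also $j(\iota_0,Y_0)=\gamma$. The map $j$ is $H_1'\times H_2'$-equivariant. If $V_1'=V_2'$, it also commutes with $s$, because
$$j(s(\iota,Y))=a\iota^{-1}c\,\iota\,\kappa(Y)^{-1}\iota^{-1}=a\bar c\,\kappa(Y)^{-1}\iota^{-1}=j(\iota,Y)^{-1}.$$

**Transversality.** Let $\mathfrak g=\mathfrak u(V_{2,K})$, and write $\mathfrak g=\mathfrak g'\oplus\mathfrak m$. Here
$$\mathfrak g'=\mathfrak u(V_2')\oplus\xi\,\mathfrak u(V_2')$$
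is the centralizer of $x_s$, and $\mathfrak m=(\operatorname{Ad}x_s-1)\mathfrak g$.

Let $\gamma'=j(\iota,Y)$ and $x'=\theta(\gamma')^{-1}\gamma'=x_s\kappa(Y)^2$. Identify $\mathfrak g$ with the tangent space at $\gamma'$ by $Z\mapsto\gamma'Z$. The tangent spaces to the $H_2$-orbit and the $H_1$-orbit are then the fixed spaces of $\theta$ and of $\theta\circ\operatorname{Ad}x'$, respectively.

Both maps are $K$-semilinear involutions preserving $\mathfrak m$. So each fixed space in $\mathfrak m$ has half the $F$-dimension of $\mathfrak m$. Their intersection is killed by $\operatorname{Ad}x'-1$. They therefore span $\mathfrak m$ whenever
$$D_1(Y)=\det(\operatorname{Ad}x'-1\mid\mathfrak m)\neq0.$$

For $Z\in\mathfrak u(V_2')$, let $\Phi_Y(Z)\in\mathfrak u(V_2')$ be the coefficient of $\xi$ in $\kappa(Y)^{-1}d\kappa_Y(Z)\in\mathfrak g'$. If $\det\Phi_Y\ne0$, then the $Y$-directions and the $H_2'$-orbit together span $\mathfrak g'$. Note that $\Phi_0=2$ and $D_1(0)\neq0$.

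For large $N$, the function
$$D_0(Y)=\det(1-\xi^2Y^2)^N\,D_1(Y)\,\det\Phi_Y,$$
with all determinants taken over $F$, is an $H_2'$-invariant polynomial. The map $j$ is defined and transversal where $D_0\ne0$. Since $D_0(0)\ne0$, invariance shows that $D_0$ is nonzero at every nilpotent element.

View $D_0$ as a function on $M_a'$. Put $D=D_0\cdot(D_0\circ s)$ if $V_1'=V_2'$, and $D=D_0$ otherwise. Then $D$ is $\Gamma'$-invariant and nonzero at $(\iota_0,Y_0)$. Theorem 4.1 and Lemma 2.1 finish the proof. ∎

## 6. Proof of Theorem A

This is a vector-valued Gelfand–Kazhdan argument; compare [CSW].

The inner product embeds $\operatorname{Hom}_{\mathrm U(V)}(\Pi,\omega_V)$ into the space of invariant bilinear forms on $\Pi\times\overline{\omega_V}$. By (W1), it is enough to prove the bound for invariant forms on $\Pi\times\omega_V$, for all $(\psi,\mu)$. Put $\pi=\Pi^\vee$, and let $\pi^{-\infty}$ be the dual of $\Pi$. Such a form is an equivariant map $\omega_V\to\pi^{-\infty}$.

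Let $(V_1,V_2)$ be a pair of $n$-dimensional spaces over $E$, and let $\lambda_i:\omega_{V_i}\to\pi^{-\infty}$ be nonzero equivariant maps. We must show that $V_1=V_2$ and that $\lambda_1,\lambda_2$ are proportional.

Identify $V_{1,K}$ with $V_{2,K}$. Then $\mathcal X=\delta G$, where $\delta$ is the $K$-linear extension of the involution in (W3) for $V_2$. Conjugation by $\delta$ takes $\pi$ to its contragredient. For $K\ne E$ this is [MVW, Ch. 4, II.1]. For $K=E$ the automorphism is $g\mapsto{}^tg^{-1}$ up to an inner one, and the statement is classical [GK]; over $\mathbb R$ it follows by comparing characters.

So there is a nondegenerate bilinear form $\beta$ on $\pi$ with $\beta(\delta g\delta\,u,gv)=\beta(u,v)$. By Schur's lemma, $\beta(v,u)=\varepsilon\beta(u,v)$ for a sign $\varepsilon$.

For $u,v\in\pi^{-\infty}$, the generalized matrix coefficient $c_{u,v}(\delta g)=\beta(u,gv)$ is a tempered generalized function on $\mathcal X$. The map $u\otimes v\mapsto c_{u,v}$ is injective because $\pi$ is irreducible. For $F=\mathbb R$, see [SZ2] for these facts and for continuity in $u,v$. The properties of $\beta$ give
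$$c_{g_1u,g_2v}(g_1\gamma g_2^{-1})=c_{u,v}(\gamma),\qquad c_{v,u}(\gamma^{-1})=\varepsilon\,c_{u,v}(\gamma).$$
Hence
$$T(\gamma)(\phi_1\otimes\phi_2)=c_{\lambda_1\phi_1,\lambda_2\phi_2}(\gamma)$$
defines a nonzero $L$-invariant element of $\mathcal D(\mathcal X,\Omega)$. By Theorem 5.1, $V_1=V_2$ and $T$ is fixed by $s$. By injectivity,
$$\lambda_1\phi_1\otimes\lambda_2\phi_2=\varepsilon\,\lambda_2\phi_1\otimes\lambda_1\phi_2\qquad\text{for all }\phi_1,\phi_2.$$
Choose $\phi_2$ and a linear functional $\ell$ with $\ell(\lambda_2\phi_2)=1$. Applying $1\otimes\ell$ gives $\lambda_1=\varepsilon\,\ell(\lambda_1\phi_2)\,\lambda_2$. ∎

## 7. Existence, and proof of Theorem B

From now on $K=E$. Call a representation $\pi$ of $\mathrm{GL}(V)$ *$V$-distinguished* if there is a nonzero $\mathrm U(V)$-invariant bilinear form on $\pi\times\overline{\omega_V}$, continuous if $F=\mathbb R$.

For irreducible $\pi$ this is equivalent to $m_V(\pi)\ne0$. In the $p$-adic case, the reason is that the isotypic components of $\omega_V$ under the compact centre are admissible and unitary [MVW, Ch. 3]. In the real case, the form gives a continuous equivariant map from $\pi$ to a Sobolev space of the harmonic oscillator. Up to constants, that oscillator comes from the Lie algebra of a compact torus of $\mathrm U(V)$. So the map sends $\pi$ continuously into the Schwartz space.

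### 7.1. The $p$-adic case

We combine the orbit analysis of [GGP] with a continuation argument in the style of [BD].

**Proposition 7.1.** *Let $F$ be $p$-adic and $V=V_1\oplus V_2$. If $\pi_i$ has finite length and is $V_i$-distinguished for $i=1,2$, then $\pi_1\times\pi_2$ is $V$-distinguished.*

*Proof.* Put $H=\mathrm U(V)$, $\omega=\overline{\omega_V}$ and $R=\mathbb C[z,z^{-1}]$. Consider the family
$$I=(\pi_1\otimes z^{\operatorname{val}\det})\times\pi_2$$
over $R$. It is the space of sections of an equivariant sheaf on the Grassmannian of subspaces $U\subset V$ of dimension $\dim V_1$. Denote the fibre at $U$ by $\tau_U$. It is a representation of $\mathrm{GL}(U)\times\mathrm{GL}(V/U)$. By Witt's theorem, $H$ has finitely many orbits on the Grassmannian.

Let $I_0\subset I$ consist of the sections supported on the open set of nondegenerate subspaces. By Frobenius reciprocity, the orbit of $V_1$ contributes to $(I_0\otimes\omega)_H$ the direct summand
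$$R\otimes(\pi_1\otimes\pi_2\otimes\omega)_{\mathrm U(V_1)\times\mathrm U(V_2)}.$$
By (W1) and the hypothesis, there is a surjective $R$-linear map $\ell_0:(I_0\otimes\omega)_H\to R$.

We claim that a nonzero $Q\in R$ kills the smooth homology $H_*(H,(I/I_0)\otimes\omega)$. It suffices to consider the orbit of one subspace $U$ with radical $X\ne0$. Its stabilizer is $MN$, where $N$ is the unipotent radical of the stabilizer of $X$ and
$$M=\mathrm{GL}(X)\times\mathrm U(U/X)\times\mathrm U(U^\perp/X).$$
By Shapiro's lemma and exactness of $N$-coinvariants, this orbit contributes the homology of $M$ with coefficients in a character twist of $(\tau_U\otimes\omega)_N$.

The subgroup $Z_X\subset N$ acts trivially on $U$ and on $V/U$, hence on $\tau_U$. By (W5), $\omega_{Z_X}$ is the quotient given by evaluation at $0$. On it, $N$ acts trivially and $\mathrm{GL}(X)$ acts by a character. Thus
$$(\tau_U\otimes\omega)_N=(\tau_U)_N\otimes\omega_{Z_X}.$$
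The image of $N$ in $\mathrm{GL}(U)\times\mathrm{GL}(V/U)$ is the product of the unipotent radicals of the stabilizers of $X$ and of $X^\perp/U$. So $(\tau_U)_N=R\otimes J$, where $J$ is a Jacquet module of finite length.

Let $t\in\mathrm{GL}(X)$ be multiplication by a uniformizer of $E$. It is central both in $M$ and in the Levi subgroup acting on $J$. It therefore acts on the coefficient module as $z^{\dim X}t_0$, where $P(t_0)=0$ for some nonzero complex polynomial $P$. A central element acts trivially on homology. Hence $P(z^{-\dim X})$ kills this homology, which proves the claim.

It follows that $Q$ kills the kernel and cokernel of $(I_0\otimes\omega)_H\to(I\otimes\omega)_H$. Since $R$ is torsion-free, $Q\ell_0$ extends to a nonzero $R$-linear map $(I\otimes\omega)_H\to R$. Its image is a principal ideal. Divide by a generator and set $z=1$ to obtain the required form. ∎

### 7.2. The real case

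We use Bernstein's method of analytic continuation [Be], as in [GSS].

**Proposition 7.2.** *Let $F=\mathbb R$, and let $V=\bigoplus V_i$ be an orthogonal sum of lines. If the character $\chi_i$ of $\mathbb C^\times$ is $V_i$-distinguished for each $i$, then $\chi_1\times\dots\times\chi_n$ is $V$-distinguished.*

*Proof.* Let $v_i$ span $V_i$. Let $B\subset G=\mathrm{GL}(V)$ be the upper triangular subgroup, with modulus character $\delta_B$. Put $H=\mathrm U(V)$ and $\chi=\bigotimes\chi_i$.

Realize $\omega_V$ on $\mathcal S(\mathbb R^n)$. By hypothesis, there is a Hermite function $\phi_0$ on which the compact torus $H\cap B$ acts by $\chi$. On the connected open set $\mathcal U=HB$, define
$$u(hb)=(\chi\delta_B^{-1/2})(b)\,\omega_V(h)\phi_0.$$
It is enough to find a nonzero generalized function on $G$, with values in $\mathcal S'(\mathbb R^n)$, that has the same $H\times B$-equivariance as $u$. Pairing it over $G/B$ with the principal series gives the required form.

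Put $p_k(g)=|\det(\langle gv_i,gv_j\rangle)_{i,j\le k}|^2$ and $p=\prod_{k=1}^np_k$. This real polynomial is left $H$-invariant and transforms on the right by a positive character $\nu$ of $B$. By the Gram–Schmidt process, $\mathcal U$ is open and closed in $\{p\ne0\}$.

The norm $\|u(g)\|_{L^2}$ is a constant times a product of real powers of the $p_k(g)$. So for $\operatorname{Re}z\gg0$, the function $u_z=p^zu$, extended by zero, is continuous on $G$ with values in $L^2(\mathbb R^n)$. It is holomorphic in $z$. It has the equivariance of $u$, with $\chi$ replaced by $\chi\nu^z$.

Locally on $\mathcal U$, we can choose $h$ and $b$ as real-analytic algebraic functions of $g$. The vector $\phi_0$ is obtained from a Gaussian by applying operators $d\rho(v)$. The formula for the metaplectic action on Gaussians therefore gives, locally,
$$u(g)(x)=c(g)\,P(g,x)\,e^{Q(g,x)}.$$
Here $P$ and $Q$ are polynomials in $x$ whose coefficients are algebraic functions of the real coordinates of $g$, and $c$ is a product of complex powers of such functions.

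Thus $u$ is real analytic on $\mathcal U\times\mathbb R^n$, and its derivatives span a finite-dimensional space over the field of rational functions in $(g,x)$. The module it generates over the Weyl algebra has finite rank and no polynomial torsion. Such a module is holonomic [SST, Theorem 1.4.15]. Bernstein's functional equation for holonomic modules now gives
$$\mathcal P(z)u_{z+1}=b(z)u_z\quad\text{on }\mathcal U\times\mathbb R^n.\tag{7.1}$$
Here $b$ is a nonzero polynomial, and $\mathcal P(z)$ is a differential operator with coefficients polynomial in $(z,g,x)$.

For $\operatorname{Re}z\gg0$, (7.1) holds on all of $G\times\mathbb R^n$. To see this, multiply $u_{z+1}$ by $\alpha(p/\epsilon)$, where $\alpha$ is smooth, equal to $0$ near $0$ and to $1$ near infinity. The error terms are fixed differential operators applied to $u_{z+1}$ times derivatives of the cutoff. These derivatives are supported where $p=O(\epsilon)$, and are locally $O(\epsilon^{-N})$, where $N$ is the order of $\mathcal P$. So the errors tend to $0$ with $\epsilon$ when $\operatorname{Re}z$ is large.

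Equation (7.1) continues $u_z$ meromorphically to $\mathbb C$. Its leading Laurent coefficient at $z=0$ is nonzero and has the equivariance of $u$. ∎

### 7.3. Proof of Theorem B

By Proposition 7.1, applied repeatedly, or by Proposition 7.2, $\Pi$ is $\bigoplus V_i$-distinguished. Theorem A then gives (a).

For (b), we need spaces $V_i$ with
$$m_{V_i}(\pi_i)\ne0,\qquad\mu(\det V_i)=e(\pi_i).$$
If $F=\mathbb R$, they exist by (W4). If $F$ has odd residual characteristic, we use [Le1, Theorem 1.2], which states that (2) and (3) hold for tempered representations. Each $\pi_i$ is tempered after a twist by a real power of $|\det|$, and such a twist changes neither $m_{V_i}(\pi_i)$ nor $e(\pi_i)$. So the $V_i$ exist, and (2) follows from (a).

Since $\mu(\det V)$ is multiplicative in orthogonal sums, (3) follows once we show that $e$ is multiplicative. Let $M_1,M_2$ be Langlands parameters of dimensions $n_1,n_2$, and put $c_i=\det M_i(-1)$. The two cross terms in the epsilon factor for $M_1\oplus M_2$ are
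$$N=M_1\otimes{}^\sigma M_2^\vee\otimes\mu^{-1}\qquad\text{and}\qquad{}^\sigma N^\vee.$$
Since $\psi_E$ is $\sigma$-invariant,
$$\epsilon(\tfrac12,N,\psi_E)\,\epsilon(\tfrac12,{}^\sigma N^\vee,\psi_E)=\det N(-1)=c_1^{n_2}c_2^{n_1}\mu(-1)^{n_1n_2}.$$
Substituting this into the definition of $e$ gives $e(M_1\oplus M_2)=e(M_1)e(M_2)$. ∎

## References

[AG] A. Aizenbud, D. Gourevitch, *Generalized Harish-Chandra descent, Gelfand pairs, and an Archimedean analog of Jacquet–Rallis's theorem*, Duke Math. J. 149 (2009).

[AGRS] A. Aizenbud, D. Gourevitch, S. Rallis, G. Schiffmann, *Multiplicity one theorems*, Ann. of Math. 172 (2010).

[Be] I. N. Bernstein, *The analytic continuation of generalized functions with respect to a parameter*, Funct. Anal. Appl. 6 (1972).

[BD] P. Blanc, P. Delorme, *Vecteurs distributions H-invariants de représentations induites, pour un espace symétrique réductif p-adique G/H*, Ann. Inst. Fourier 58 (2008).

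[CG] R. Chen, W. T. Gan, *Twisted Gan–Gross–Prasad problem for certain tempered L-packets*.

[CSW] F. Chen, B. Sun, Y. Weng, *Vector-valued Gelfand–Kazhdan criterion*, arXiv:2601.23199.

[GGP] W. T. Gan, B. H. Gross, D. Prasad, *Twisted GGP problems and conjectures*, Compositio Math. 159 (2023); arXiv:2204.10108.

[GK] I. M. Gelfand, D. Kazhdan, *Representations of the group GL(n,K) where K is a local field*, in Lie Groups and Their Representations, 1975.

[GSS] D. Gourevitch, S. Sahi, E. Sayag, *Invariant functionals on Speh representations*, Transform. Groups 20 (2015).

[HKS] M. Harris, S. Kudla, W. J. Sweet, *Theta dichotomy for unitary groups*, J. Amer. Math. Soc. 9 (1996).

[JR] H. Jacquet, S. Rallis, *Uniqueness of linear periods*, Compositio Math. 102 (1996).

[Ku] S. Kudla, *Splitting metaplectic covers of dual reductive pairs*, Israel J. Math. 87 (1994).

[Le1] N. H. Le, *The local twisted Gan–Gross–Prasad conjecture for GL(V)/U(V)*, arXiv:2504.21002.

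[Le2] N. H. Le, *The local twisted Gan–Gross–Prasad conjecture for U(V_K)/U(V)*, arXiv:2511.01301.

[MVW] C. Mœglin, M.-F. Vignéras, J.-L. Waldspurger, *Correspondances de Howe sur un corps p-adique*, Lecture Notes in Math. 1291, 1987.

[SST] M. Saito, B. Sturmfels, N. Takayama, *Gröbner Deformations of Hypergeometric Differential Equations*, Springer, 2000.

[Sun] B. Sun, *Multiplicity one theorems for Fourier–Jacobi models*, Amer. J. Math. 134 (2012); arXiv:0903.1417.

[SZ1] B. Sun, C.-B. Zhu, *Multiplicity one theorems: the Archimedean case*, Ann. of Math. 175 (2012).

[SZ2] B. Sun, C.-B. Zhu, *A general form of Gelfand–Kazhdan criterion*, Manuscripta Math. 136 (2011).
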